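\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fr}{\mathfrak r}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\RE}{Re}

\title[Kinetic limit for a nonlinear random matrix model]{Kinetic Limit and Rayleigh--Jeans Thermalization for a Nonlinear Random Matrix Model}
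\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the \emph{kinetic wave equation} for the cubic Schr\"odinger equation whose linear part is an $N\times N$ GUE matrix. The result holds on arbitrarily long kinetic time intervals and for every coupling $N^{-\alpha}$ with $0<\alpha<1/2$. This proves a conjecture of Dubach, Germain and Harrop-Griffiths, who reached the power $2/3$ of the kinetic time. We deduce \emph{thermalization} to the Rayleigh--Jeans distribution, with an explicit condensation threshold. The proof uses no diagrammatic expansion. Its main step is a bound on the linearized flow that is uniform in $N$.
\end{abstract}
\maketitle

{\footnotesize\noindent Keywords: Wave turbulence, kinetic limit, thermalization, condensation, Haar unitary matrix\\
MSC Classes: 60B20, 35Q55, 82C40}

\section{Introduction}
We consider $N$ classical oscillators whose amplitudes $u=(u_x)\in\C^N$ evolve according to
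\begin{equation}\label{eq:nls}
\ii\partial_tu=Hu+\eps|u|^2u .
\end{equation}
The cube is taken entrywise, and $H$ is a GUE matrix with $\E|h_{xy}|^2=1/N$. This is a model for weakly nonlinear waves in a chaotic medium. Write $H=U\Lambda U^*$, where $\Lambda=\mathrm{diag}(\lambda_1\le\dots\le\lambda_N)$ and $U$ is an independent Haar unitary, and let $a=U^*u$.

For $\eps=0$ the occupations $|a_k|^2$ are conserved. For small $\eps$ and occupations of order one, wave turbulence theory predicts that they change on the \emph{kinetic time scale} $\eps^{-2}$:
\begin{equation}\label{eq:goal}
\E|a_k(\tau\eps^{-2})|^2\approx n_\tau(\gamma_k).
\end{equation}
Here $\gamma_k$ is the $k/N$-quantile of $\rho(\lambda)=\frac1{2\pi}\sqrt{[4-\lambda^2]_+}$, and $n_\tau$ solves the \emph{kinetic wave equation}
\begin{equation}\label{eq:kwe}
\partial_\tau n(\lambda)=4\pi\int\delta(\lambda-\omega_1+\omega_2-\omega_3)\,n\,n_1n_2n_3\Big(\frac1n-\frac1{n_1}+\frac1{n_2}-\frac1{n_3}\Big)\prod_{j=1}^3\rho(\omega_j)\dd\omega_j
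\end{equation}
on $[-2,2]$, with $n_j=n(\omega_j)$ under the integral. Dubach, Germain and Harrop-Griffiths \cite[Section~1.4]{DGH} conjectured \eqref{eq:goal} for $\tau\lesssim1$ and $N^{-1/2}\ll\eps\ll1$. This is the range in which the kinetic time is long, but shorter than the inverse level spacing. They proved the first order expansion of \eqref{eq:goal} for times $t\ll\eps^{-4/3}$, during which the occupations change by $o(1)$.

\medskip
Our first result (Theorem~\ref{thm:stab}) bounds the Jacobian of the flow, after removal of a global phase, by $C\ee^{C\eps^2t}$. A direct Gronwall argument gives at best the rate $\eps$.

Our second result (Theorem~\ref{thm:kin}) proves the conjecture for all power laws in the conjectured range, and on every bounded interval of $\tau$.

Our third result (Theorem~\ref{thm:therm}) identifies the limit $\tau\to\infty$. It is a Rayleigh--Jeans distribution. If the energy per unit mass exceeds one in modulus, there is also a condensate at a spectral edge.

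\medskip
The proofs rest on a cancellation in the Wick ordered nonlinearity. We rotate a small random block of rows of $U$, as in Kac's walk \cite{Kac}. An exact identity splits the nonlinearity into two parts. The first averages to zero under such rotations. The second is controlled by the response of the solution on the rotated block. Both are bounded by a smoothing estimate in the sense of Kato \cite{Kato}, on $L^2$ of the unitary group. Its proof uses the Efron--Stein decomposition \cite{ES} and the mechanism of fluctuation averaging \cite{EKYY}. No logarithm is lost, so the resulting bound can be iterated.

To run this argument we need that the Jacobian depends weakly on each row of $U$. This follows from a time-integrated bound on $\tr(W\ee^{\ii tH}W'\ee^{-\ii tH})$ for traceless diagonal $W,W'$. For fixed observables, such quantities are governed by two-resolvent laws. The gain from tracelessness is that of \cite{CES}, and the time evolution of diagonal observables is computed in \cite{EHV}. We prove a bound that is uniform in the observables. Our use of matrix concentration and of square root cancellation in time is related to the work of Black, Drogin and Hern\'andez \cite{BDH} on the linear random Schr\"odinger equation. Once stability is known, one integration by parts on the unitary group produces the collision operator.

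\medskip
Let us place this among earlier derivations. Lukkarinen and Spohn \cite{LS} treated equilibrium correlations on the lattice. For the cubic equation on large tori in dimension at least three, Deng and Hani reached the kinetic time \cite{DH1} and then the full lifespan of the kinetic solution \cite{DH2}, following \cite{BGHS}. These works expand in Feynman diagrams and use the plane wave eigenbasis. For the FPUT chain, Vassilev and Wu \cite{VW} recently reached the power $2/3$ of the kinetic time. For \eqref{eq:nls} we know of no result beyond \cite{DGH}. Thermalization was observed numerically by Frahm and Shepelyansky \cite{FS} in the real symmetric version of the model, at weaker coupling than ours. On condensation of classical waves and the corresponding entropy maximizers, see \cite{CJPPR,EGLM}.

\medskip
Section~\ref{sec:main} states the results, and Sections~\ref{sec:stab}--\ref{sec:therm} prove them in turn. Two auxiliary lemmas are proved in Appendix~\ref{app}.

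\subsection*{Notations}
The scalar product $\langle\cdot,\cdot\rangle$ is linear in its second argument, $\|\cdot\|$ is the Euclidean or operator norm, and $\langle A\rangle=N^{-1}\tr A$. We put $\xi_x=U^*e_x$, so that $u_x=\langle\xi_x,a\rangle$, and $\hat\mu(\sigma)=\int\ee^{-\ii\sigma\lambda}\mu(\mathrm d\lambda)$. Primes on maps of $\C^N$ denote real derivatives.

A quantity is \emph{negligible} if it is $O(N^{-p})$ for all $p$. An event holds \emph{with very high probability} (w.v.h.p.) if its complement has negligible probability. We write $A\prec B$ if $|A|\le N^cB$ w.v.h.p.\ for each $c>0$. Such statements are uniform in deterministic parameters. We extend them to suprema over time parameters by polynomially fine grids, without further mention.

For $X\in\mathfrak u(N)$ let $\partial_Xg(U)=\frac{\mathrm d}{\mathrm ds}g(\ee^{sX}U)|_{s=0}$. The \emph{elementary} generators are
\[
\ii e_xe_x^*,\qquad (e_xe_y^*-e_ye_x^*)/\sqrt2,\qquad \ii(e_xe_y^*+e_ye_x^*)/\sqrt2\qquad(x<y).
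\]
They form an orthonormal basis for the Hilbert--Schmidt norm, and $\sum_X$ runs over them.

\section{Main Results}\label{sec:main}
\begin{assumption}[Coupling and initial data]\label{ass}
For a fixed $\delta>0$ we have $N^{-1/2+\delta}\le\eps\le N^{-\delta}$. The initial state is $u(0)=Ua^0$, where $a^0$ is deterministic and
\[
\max_k\big||a_k^0|^2-n_0(\gamma_k)\big|\le N^{-1/2}
\]
for a fixed Lipschitz function $n_0\ge0$ on $[-2,2]$.
\end{assumption}

Our errors are measured by
\[
\psi:=\eps+(\eps\sqrt N)^{-1}\le2N^{-\delta}.
\]
The mass $\|u\|^2$ is conserved. After multiplying $u$ by a time-dependent global phase, we may therefore replace \eqref{eq:nls} by its Wick ordered form
\begin{equation}\label{eq:wick}
\ii\partial_ta=\Lambda a+\eps U^*F(Ua),\qquad F(u):=\cC(u)-\frac{2\|u\|^2}{N+1}u,\qquad\cC(u):=|u|^2u.
\end{equation}
Let $J(t,s)$ be the real linear propagator of the linearized equation
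\begin{equation}\label{eq:lin}
\ii\partial_tv=\Lambda v+\eps U^*F'(u)Uv .
\end{equation}

\subsection{Results}
Throughout, Assumption~\ref{ass} holds and $\tau_0\ge1$ is arbitrary but fixed.

\begin{thm}[Stability]\label{thm:stab}
There is a constant $C_0$, depending only on $\|n_0\|_\infty$, such that w.v.h.p.
\[
\|J(t,s)\|\le C_0\ee^{C_0\eps^2(t-s)}\qquad\text{for all }0\le s\le t\le\tau_0\eps^{-2}.
\]
Moreover, $\sup_{t\le\tau_0\eps^{-2}}\|u(t)\|_\infty\prec1$.
\end{thm}

\begin{thm}[Kinetic limit]\label{thm:kin}
Let $n_\tau$ be the global solution of \eqref{eq:kwe} with initial value $n_0$. For large $N$,
\[
\sup_{\tau\le\tau_0}\frac1N\sum_k\Big|\E|a_k(\tau\eps^{-2})|^2-n_\tau(\gamma_k)\Big|\le\psi^{1/4}.
\]
Moreover, for any deterministic numbers $|f_k|\le1$, w.v.h.p.
\[
\sup_{\tau\le\tau_0}\Big|\frac1N\sum_kf_k\big(|a_k(\tau\eps^{-2})|^2-n_\tau(\gamma_k)\big)\Big|\le\psi^{1/4}.
\]
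\end{thm}

\begin{thm}[Thermalization and condensation]\label{thm:therm}
Suppose that $n_0>0$ on $[-2,2]$. Put $\mathfrak m=\int n_0\rho$ and $q=\mathfrak m^{-1}\int\lambda n_0\rho$, and define
\[
\frac{\mu_\infty}{\mathfrak m}:=
\begin{cases}
\dfrac{\rho(\lambda)\dd\lambda}{1+q^2-q\lambda}&\text{if }|q|\le1,\\[3mm]
(2-|q|)\dfrac{\rho(\lambda)\dd\lambda}{2\mp\lambda}+(|q|-1)\,\delta_{\pm2}&\text{if }\pm q>1.
\end{cases}
\]
Then, for every continuous $\varphi$, with the inner limit in probability,
\[
\lim_{\tau\to\infty}\lim_{N\to\infty}\frac1N\sum_k\varphi(\lambda_k)|a_k(\tau\eps^{-2})|^2=\int\varphi\dd\mu_\infty.
\]
\end{thm}

\subsection{Discussion}
In \cite{DGH} the dimension is $2N'+1$, the coupling is $\eps=\mu^2/N'$ with $\mu=(N')^\beta$, and $a^0_k=A(k/N')$ with $A\in C^1$. Their range $1/4<\beta<1/2$ and their data are covered by Assumption~\ref{ass}. Their kinetic equation is \eqref{eq:kwe} in the quantile variable, and we use their $\ell^1$ norm. Our error is absolute, so at very short times their relative error bound is more precise.

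Of the GUE we use only that $U$ is Haar distributed and that the eigenvalues are rigid. We do not treat general Wigner matrices, or couplings within a factor $N^{o(1)}$ of the ends of the range. In Theorem~\ref{thm:therm} the limit $N\to\infty$ is taken first.

\section{Stability: Proof of Theorem \ref{thm:stab}}\label{sec:stab}
Fix $\kappa>0$ sufficiently small in terms of $\delta$, and put
\[
T=\tau_0\eps^{-2},\qquad R=\lceil N^\kappa\rceil,\qquad L=R^{40}.
\]
We write $A\lessapprox B$ for $A\le L^CB$, where exponents $C$ of $L$ are always absolute constants. Thus $L^C\psi^c=o(1)$ for all exponents $C$ and $c>0$ that occur. Constants in $\lesssim$ may depend on all fixed parameters. Constants denoted by $C_0$ depend only on $\|n_0\|_\infty$.

By eigenvalue rigidity \cite{EYY}, w.v.h.p.
\begin{equation}\label{eq:rigid}
\max_k|\lambda_k-\gamma_k|\le N^{-1/2},\qquad\sup_E\Big|\#\{k:\lambda_k\le E\}-N\int_{-\infty}^E\rho\Big|\le R .
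\end{equation}
From now on we fix such a $\Lambda$, so that only $U$ is random.

We use two standard concentration inequalities. The logarithmic Sobolev inequality on $\mathrm U(N)$ \cite{MM} gives $\mathbb P(|h-\E h|>s)\le2\ee^{-cNs^2}$ for $1$-Lipschitz $h$. By \cite{AS} it also gives
\begin{equation}\label{eq:conc}
\|h-\E h\|_{L^p}\le C\sqrt{p/N}\,\big\||\nabla h|\big\|_{L^p},\qquad p\ge2.
\end{equation}
Next, let $\Phi$ be a Lipschitz function of $N$ independent uniform phases, with values in operators of rank at most $N$. Then
\begin{equation}\label{eq:matconc}
\big\|\|\Phi-\E\Phi\|\big\|_{L^p}\le C\sqrt{p+\log N}\,\|\mathsf v\|_{L^p},\qquad
\mathsf v^2:=\Big\|\sum_k\partial_k\Phi\,\partial_k\Phi^*\Big\|+\Big\|\sum_k\partial_k\Phi^*\partial_k\Phi\Big\|.
\end{equation}
This is the Maurey--Pisier inequality \cite{Pisier} followed by the bound for Gaussian matrix series \cite{Tropp}, since a uniform phase is a Lipschitz function of a Gaussian variable.

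For a path $g$ on an interval $I\subset[0,T]$, put $\tilde g(t)=\ee^{\ii t\Lambda}g(t)$ and
\[
\|g\|_\cV:=\sup_t\|g(t)\|+\sup_{s<t}\frac{\|\tilde g(t)-\tilde g(s)\|}{\eps\sqrt{t-s}} .
\]
Define $\|g\|_*\le\|g\|_\cV$ in the same way, with $\sqrt{t-s+L}$ in the denominator. We call $g$ a \emph{free wave} if $\tilde g$ is constant.

If $\|g\|_\cV\le1$, then $\tilde g$ has a \emph{dyadic decomposition} into its initial value, $O(\log N)$ step functions and a remainder $O(\eps)$. The $j$-th step function is constant on each of $2^j$ equal subintervals and has size at most $\eps(2^{-j}|I|)^{1/2}$. Summing squares over the subintervals, we see that an $L^2(I)$ estimate for a bounded operator applied to free waves extends to such paths, at the cost of a factor $O(\log N)$.

Let $(\cG h)(t)=\int_{s<t}\ee^{-\ii(t-s)\Lambda}h(s)\dd s$ act on $L^2(I;\C^N)$. Let $\cG_0$ be the same operator with the scalar kernel $\langle\ee^{-\ii(t-s)\Lambda}\rangle$. The next lemma is proved in Appendix~\ref{app}.

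\begin{lemma}[Linear estimates]\label{lem:linear}
We have $\|\cG_0\|\le2\ee$. W.v.h.p.\ the following hold for all intervals $I\subset[0,T]$.
\begin{itemize}
\item[(a)] $\|\xi_x^*(\cG-\cG_0)\xi_y\|_{L^2(I)\to L^2(I)}\le R\psi$ for all $x,y$.
\item[(b)] For all $x$ and all paths $g$,
\[
\|\langle\xi_x,g\rangle\|_{L^2(I)}\lesssim\log N\,\|g\|_\cV,\qquad\int_I\|Ug\|_{\ell^3}^3\dd t\le R\Big(1+\frac{|I|}{\sqrt N}\Big)\|g\|_*^3 .
\]
\item[(c)] For all paths $W$ of diagonal matrices,
\[
\Big\|\int_I\ee^{\ii t\Lambda}U^*(W-\langle W\rangle)U\ee^{-\ii t\Lambda}\dd t\Big\|_\HS^2+\Big\|\int_I\ee^{\ii t\Lambda}U^*W\bar U\ee^{\ii t\Lambda}\dd t\Big\|_\HS^2\le R\int_I\|W\|_\HS^2\dd t.
\]
\end{itemize}
\end{lemma}

We prove the theorem by a continuity argument in a time horizon $t_*\le T$. Let $K$ be a large constant and $\tilde J(t,s)=\ee^{\ii t\Lambda}J(t,s)\ee^{-\ii s\Lambda}$. For intervals $I=[s,t]\subset[0,t_*]$ with $|I|\le(K\eps)^{-2}$, put
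\begin{equation}\label{eq:M}
\cM_I:=\frac{\|\tilde J(t,s)-1\|}{K\eps\sqrt{|I|+L}},\qquad
\cM:=\max\Big\{\sup_{t\le t_*}\frac{\|u(t)\|_\infty}R,\ \sup_I\cM_I\Big\}.
\end{equation}
Let $\chi\in[0,1]$ be a smooth function of $\cM$ that equals $1$ for $\cM\le3$ and $0$ for $\cM\ge4$. On $\{\cM\le5\}$ we have $\|J\|\lesssim1$, so $a$, $J$ and their derivatives are polynomially bounded in $N$ there. Exceptional events therefore contribute only negligible terms to the expectations below, and we omit these terms.

\begin{lemma}[Derivative bounds]\label{lem:deriv}
Let $f$ be a deterministic diagonal matrix with $\|f\|\le1$. Outside an event of negligible probability, $\cM\le4$ implies the following on $[0,t_*]$.
\begin{itemize}
\item[(a)] $\|Ufa(t)\|_\infty\le R^{1/2}$. For $g\in\{u,F(u)\}$, the operator $\Phi_g\theta=\int\theta(t)g(t)\dd t$ from $L^2$ to $\C^N$ has norm at most $R^4L^{1/4}\sqrt N$.
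\item[(b)] If $\|X\|_\HS=1$, then $\|\partial_Xa\|_\cV\lessapprox\sqrt N$ and $|\partial_X\cM_I|\le\sqrt N/R$.
\item[(c)] If $X$ is elementary, then $\|\partial_Xa\|_\cV\lessapprox1$ and $\|U\partial_Xa(t)\|_\infty\lessapprox\psi$. Moreover, $Z_X:=\partial_X(U^*F'(u)U)$ satisfies $\eps\int|\langle w,Z_Xv\rangle|\dd t\lessapprox\psi\|v\|_\cV\|w\|_\cV$ for all paths $v,w$.
\item[(d)] $\sum_X\|(\partial_XJ(t,s))v\|^2\lessapprox N\eps^2(t-s)\|v\|^2$ for all $v\in\C^N$.
\end{itemize}
\end{lemma}

\begin{lemma}[Main estimate]\label{lem:main}
Let $K$ be large in terms of $\|n_0\|_\infty$. If $\cM\le2$ w.v.h.p., then $\E\chi\cM_I\le C_0/K$ for all $I$ in \eqref{eq:M}.
\end{lemma}

These lemmas are proved in Sections~\ref{sec:deriv} and~\ref{sec:mainest}. Choose $K\ge2C_0$, and suppose that $\mathbb P(\cM\le3/2)\ge1/2$. This holds for $t_*=0$, since $Ua^0$ is uniform on a sphere.

By Lemma~\ref{lem:deriv}(a), w.v.h.p.\ the first term in the maximum \eqref{eq:M} is inactive when $1\le\cM\le4$. By Lemma~\ref{lem:deriv}(b) and \eqref{eq:conc}, the function $\min\{\max\{\cM,1\},4\}$ thus differs from a constant by $\prec1/R$. Hence $\cM\le2$ w.v.h.p. Lemma~\ref{lem:main} now gives $\E\chi\cM_I\le1/2$. Applying \eqref{eq:conc} to $\chi\cM_I$, we obtain $\cM\le1$ w.v.h.p.

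On this event, increasing $t_*$ by $N^{-2}$ increases $\cM$ by less than $1/2$, because $\|\partial_tu\|\lesssim N^{3/2}$ and $\|F'(u)\|\lesssim N$. So we can iterate until $t_*=T$. Only the probability $1/2$ is passed from step to step, so the exceptional probabilities do not accumulate. Finally, $\cM\le1$ gives $\|J\|\le3$ on intervals of length $(K\eps)^{-2}$, and $\kappa$ is arbitrarily small. This proves Theorem~\ref{thm:stab}. \qed

\subsection{Proof of Lemma \ref{lem:deriv}}\label{sec:deriv}
We work on $\{\cM\le5\}$ and on the event of Lemma~\ref{lem:linear}. The flow is Hamiltonian, so the real transpose of $J$ is
\begin{equation}\label{eq:sympl}
J^{\mathsf T}=\ii J^{-1}\ii^{-1}.
\end{equation}
Hence the following bounds also hold backwards in time and for the adjoint equation. We have $\|\tilde J(t,s)-1\|\lesssim\eps\min\{\sqrt{t-s+L},R^2(t-s)\}$. By Duhamel's formula, a solution of \eqref{eq:lin} with an additional source $\eps h$ therefore obeys
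\begin{equation}\label{eq:forced}
\|v\|_*+R^{-1}L^{-1/4}\|v\|_\cV\lesssim\|v(s)\|+\|h\|_{L^2}.
\end{equation}
Apply the first bound of Lemma~\ref{lem:linear}(b) to $\bar f$ times an adjoint solution. By duality, solutions with zero initial value satisfy
\begin{equation}\label{eq:local}
\|v\|_\cV\lessapprox\|p\|_{L^\infty}\qquad\text{if }h(t)=p(t)f\xi_x\text{ with scalar }p.
\end{equation}
Next,
\begin{equation}\label{eq:F2}
F''(u)[v,b]=4\RE(\bar uv)b+2uv\bar b-\tfrac4{N+1}\big(\RE\langle u,v\rangle b+\RE\langle u,b\rangle v+\RE\langle v,b\rangle u\big).
\end{equation}
H\"older's inequality and the second bound of Lemma~\ref{lem:linear}(b) give
\begin{equation}\label{eq:hess}
\eps\int_I|\langle Uw,F''(u)[Uv,Ub]\rangle|\dd t\lesssim\eps R^2\Big(1+\frac{|I|}{\sqrt N}\Big)\|v\|_*\|w\|_*\|b\|_* .
\end{equation}

\smallskip\noindent\underline{Proof of (a):}
Replace $U$ by $UD$, where $D$ is diagonal with independent uniform phases. This preserves the law of $U$, fixes $H$, and randomizes the phases of $a^0$. By \eqref{eq:forced} and \eqref{eq:hess}, the gradient of $\cM$ in these phases is $\lesssim R^{-1}+R^2(L^{-1/2}+\psi)\lesssim R^{-1}$.

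Suppose that $\Phi$ is polynomially bounded on $\{\cM\le5\}$ and is multiplied by $\ee^{\ii\alpha}$ when $a^0$ is. Let $\chi_1$ be a smooth cutoff of $\cM$ between $4$ and $5$. Then $\chi_1^m\Phi$ has mean zero over the phases, and we apply \eqref{eq:matconc} to it. The derivative of the cutoff contributes
\[
\lesssim R^{-1}\chi_1^{m-1}\|\Phi\|\le R^{-1/2}\chi_1^m\|\Phi\|+R^{-m/2}N^C .
\]
The first term is absorbed into the left side of \eqref{eq:matconc}, and the second is at most $1/N$ for large $m$. Thus, for deterministic $\mathsf v_0\ge1/N$,
\begin{equation}\label{eq:phase}
\mathsf v\le\mathsf v_0\text{ w.v.h.p.\ on }\{\cM\le5\}\quad\Longrightarrow\quad\mathbf 1_{\cM\le4}\|\Phi\|\prec\mathsf v_0 .
\end{equation}
For $\Phi=(Ufa(t))_x$ we have $\mathsf v\lesssim\|J\|\lesssim1$. For $\Phi_g$, the mass does not depend on the phases. So a variation of $g_x$ is bounded by $O(R^2)$ times that of $u_x$. Then \eqref{eq:forced} and Lemma~\ref{lem:linear}(b), used for each $x$, give
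\[
\sum_k\|\partial_k\Phi_g^*w\|^2\lesssim R^4T\|w\|^2,\qquad
\sum_k\|\partial_k\Phi_g\theta\|^2\lesssim NR^6L^{1/2}(\log N)^2\|\theta\|_{L^2}^2 .
\]
Since $T\le N$, \eqref{eq:phase} proves (a).

\smallskip\noindent\underline{Proof of (b):}
The path $b_X=\partial_Xa$ vanishes initially and solves \eqref{eq:lin} with source $\eps U^*\cC_X(u)$, where
\begin{equation}\label{eq:CX}
\cC_X(u):=\cC'(u)Xu-X\cC(u)=F'(u)Xu-XF(u).
\end{equation}
Since $\|Xg\|_{L^2}\le\|X\|_\HS\|\Phi_g\|$, part (a) and \eqref{eq:forced} give $\|b_X\|_*\lesssim R^6L^{1/4}\sqrt N$ and $\|b_X\|_\cV\lessapprox\sqrt N$.

A matrix element of $\partial_XJ$ is bounded by $\eps\int_I|\langle w,Z_Xv\rangle|$, where $v$ and $w$ are normalized solutions of \eqref{eq:lin} and of its adjoint. Here
\begin{equation}\label{eq:Z}
UZ_XU^*=\cC_X'(u)+F''(u)[Ub_X,\cdot\,],\qquad\cC'_X(u)=[F'(u),X]+F''(u)[Xu,\cdot\,].
\end{equation}
The commutator contributes $\lesssim\eps R^2|I|$. For the term with $b_X$ we use \eqref{eq:hess}. For the term with $Xu$ we use Cauchy--Schwarz, part (a) and $\|Uv\|_{\ell^4}^4\lesssim\|Uv\|_{\ell^3}^3$. Both contribute $\lesssim\eps R^8L^{1/4}\sqrt N(1+|I|/\sqrt N)$. Hence
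\[
|\partial_X\cM_I|\lesssim R^8(L^{-1/4}+L^{1/4}\psi)\sqrt N=o(\sqrt N/R).
\]

\smallskip\noindent\underline{Proof of (c):}
Now $\cC_X(u)$ depends on, and is supported on, at most two sites. So $\|b_X\|_\cV\lessapprox1$ by \eqref{eq:local}. In the first formula of \eqref{eq:Z}, the term $\cC_X'$ contributes $\lessapprox\eps$ by Lemma~\ref{lem:linear}(b), and the other term contributes $\lessapprox\psi$ by \eqref{eq:hess}. In particular $\|\partial_XJ\|\lessapprox\psi$, and all this holds on $\{\cM\le5\}$. The derivative of $b_X(t)$ in the initial data is $\partial_XJ(t,0)$. Thus \eqref{eq:phase} with $\Phi=(Ub_X(t))_x$ gives the remaining bound.

\smallskip\noindent\underline{Proof of (d):}
Let $\|v\|=1$, $I=[s,t]$ and $v(r)=J(r,s)v$. By the dual of Lemma~\ref{lem:linear}(b), the term $\cC_X'$ in \eqref{eq:Z} contributes a vector of squared norm $\lessapprox\eps^2\int_I(|(Uv)_x|^2+|(Uv)_y|^2)$, where $x,y$ are the sites of $X$. The sum over $X$ is $\lessapprox N\eps^2|I|$.

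For the other term, the sum of the squared norms is
\[
\eps^2\Big\|\int_I\tilde J(t,r)\,\ii\,\Theta(r)\mathcal B(r)\dd r\Big\|_\HS^2,
\]
where $\mathcal B(r)X=\tilde b_X(r)$ and $\Theta(r)b=\ee^{\ii r\Lambda}U^*F''(u)[Uv(r),U\ee^{-\ii r\Lambda}b]$. By \eqref{eq:F2}, $\Theta$ consists of the two integrands of Lemma~\ref{lem:linear}(c), with $\|W\|_\HS\lesssim R$, and an error of Hilbert--Schmidt norm $O(N^{-1/2})$. So $\|\Theta\|_\HS\lessapprox1$ and $\|\int_{I'}\Theta\|_\HS\lessapprox|I'|^{1/2}$ for all subintervals $I'$.

In operator norm, $\tilde J(t,\cdot)$ and $N^{-1/2}\mathcal B$ are $\lessapprox1$ and have increments $\lessapprox\eps|r-r'|^{1/2}$; for $\mathcal B$ this is (b). Take the dyadic decomposition of the multiplier $\Theta\mapsto\tilde J\,\ii\,\Theta\mathcal B$. Its initial value contributes $\lessapprox\sqrt{N|I|}$ to the integral. Each level, and the remainder, contributes $\lessapprox\eps|I|\sqrt N\lesssim\sqrt{N|I|}$. This proves (d). \qed

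\subsection{Proof of Lemma \ref{lem:main}}\label{sec:mainest}
A \emph{field} is a polynomially bounded function $g(U)\in\C^N$ with $g(DU)=g(U)$ for all diagonal unitaries $D$. Note that $a$, $J$ and $\chi$ have this invariance. We also allow finite families of fields; norms and absolute values then include an $\ell^2$ sum over the family. Put
\[
\tn g^2:=N^{-1}\E\|g\|^2,\qquad\cN:=-N^{-1}\sum_X\partial_X^2 .
\]
In this proof, the $\cV$ norm of a path of fields is formed with $\tn\cdot$.

Let $\Av_B$ be the average over all sets $B$ of $L$ sites. The term w.v.h.p.\ now includes this and other auxiliary randomness. Define
\[
\pi_B:=U^*\mathbf 1_BU,\qquad P_Bg(U):=\int_{\mathrm U(B)}g(VU)\dd V,\qquad Q_B:=1-P_B .
\]
The orthogonal projection $Q_B$ commutes with $\Lambda$, $\cN$ and $\pi_B$. If $B\cap B'=\emptyset$, it also commutes with $\pi_{B'}$ and $Q_{B'}$. A given pair of sites lies in $B$ with probability at most $L^2/N^2$. So the Poincar\'e inequality on $\mathrm U(B)$ gives
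\begin{equation}\label{eq:poinc}
N\Av_B\tn{Q_Bg}^2\le L^2\tn{\cN^{1/2}g}^2 .
\end{equation}
For families $\phi=(\phi_B)$ with $\phi_B=\pi_B\phi_B$, let $\tn\phi^2=L^{-1}\Av_B\E\|\phi_B\|^2$. The map $g\mapsto(\pi_Bg)_B$ is an isometry. Hence
\[
Yg:=(\pi_BQ_Bg)_B,\qquad Y^*\phi=\frac NL\Av_BQ_B\phi_B
\]
are contractions. For time-dependent $\phi$, put
\[
\|\phi\|_2^2:=\int_I\tn\phi^2\dd t,\qquad\|\phi\|_+^2:=\|\phi\|_2^2+N\Av_{B,B'}\mathbf 1_{B\cap B'=\emptyset}\int_I\E\|Q_{B'}\phi_B\|^2\dd t .
\]

\smallskip\noindent\underline{Step 1: Smoothing estimates.}
With the scalar product given by $\int_I\tn\cdot^2$, we claim that
\begin{align}
|\langle Y^*\phi,\cG Y^*\phi'\rangle|&\le2\ee\|\phi\|_2\|\phi'\|_2+L^C\psi\|\phi\|_+\|\phi'\|_+,\label{eq:S1}\\
\|Yg\|_2&\lessapprox\|(1+\psi\cN)^{1/2}g\|_\cV.\label{eq:S2}
\end{align}
In \eqref{eq:S1}, the operator $\cG_0$ gives the first term. The rest equals
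\[
\frac N{L^2}\Av_{B,B'}\E\big\langle Q_B\phi_B,(\cG-\cG_0)Q_{B'}\phi'_{B'}\big\rangle_{L^2(I;\C^N)} .
\]
By Lemma~\ref{lem:linear}(a), w.v.h.p.
\begin{equation}\label{eq:blocks}
\|\pi_B(\cG-\cG_0)\pi_{B'}\|\le LR\psi .
\end{equation}
A given block meets a random one with probability at most $L^2/N$. So intersecting blocks contribute $\lessapprox\psi\|\phi\|_2\|\phi'\|_2$. For disjoint blocks, the commutation relations let us replace the two vectors by $Q_BQ_{B'}\phi_B$ and $Q_{B'}Q_B\phi'_{B'}$. These still lie in the ranges of $\pi_B$ and $\pi_{B'}$. Now \eqref{eq:blocks} and Cauchy--Schwarz prove \eqref{eq:S1}.

For \eqref{eq:S2} it suffices to treat free waves. Choose $\lfloor N/L\rfloor$ disjoint blocks $B_i$ uniformly at random. For a set $\mathcal S$ of indices, let
\[
g_{\mathcal S}=\prod_{i\in\mathcal S}Q_{B_i}\prod_{i\notin\mathcal S}P_{B_i}\,g,\qquad\pi_{\mathcal S}=\sum_{i\in\mathcal S}\pi_{B_i}.
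\]
The event that \eqref{eq:blocks} holds for all pairs of these blocks is invariant under $\prod_i\mathrm U(B_i)$. On it, $\|\pi_{\mathcal S}(\cG+\cG^*)\pi_{\mathcal S}\|\lessapprox1+\psi|\mathcal S|$. Orthogonality of the $g_{\mathcal S}$ and a $TT^*$ argument give
\[
\sum_i\int_I\tn{\pi_{B_i}Q_{B_i}\ee^{-\ii t\Lambda}g}^2\dd t\lessapprox\sum_{\mathcal S}(1+\psi|\mathcal S|)\tn{g_{\mathcal S}}^2=\tn g^2+\psi\sum_i\tn{Q_{B_i}g}^2 .
\]
Averaging over the blocks and using \eqref{eq:poinc} proves \eqref{eq:S2}.

\smallskip\noindent\underline{Step 2: Decomposition of the nonlinearity.}
Call a path of fields $v$ on $I$ \emph{admissible} if it solves \eqref{eq:lin}, vanishes where $\chi=0$, and satisfies
\[
\|v(t)\|^2\le C_0N\quad\text{for all }U,\qquad\|\cN^{1/2}v\|_\cV\lessapprox1 .
\]
By phase invariance and Lemma~\ref{lem:deriv}(c), the path $v^a:=\ii\chi a$ is admissible.

Fourth moments on the sphere give $\mathbf 1_B\int_{\mathrm U(B)}V^{-1}\cC(Vu)\dd V=\frac2{L+1}\|\mathbf 1_Bu\|^2\mathbf 1_Bu$. Averaging over $B$, we obtain the exact identity
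\begin{equation}\label{eq:kac}
F(u)=c_L\frac NL\Av_B\mathbf 1_B\Big(\cC(u)-\int_{\mathrm U(B)}V^{-1}\cC(Vu)\dd V\Big),\qquad c_L=\frac{(L+1)(N-1)}{(L-1)(N+1)}\le3 .
\end{equation}
Write $\cC^U(a)=U^*\cC(Ua)$. Differentiating \eqref{eq:kac} in the direction of an admissible $v$ gives
\begin{equation}\label{eq:split}
U^*F'(u)Uv=c_L(Y^*\phi'+\Xi),\qquad\phi'_B=\pi_B(\cC^U)'(a)v,\qquad\Xi=\frac NL\Av_B\Xi_B,
\end{equation}
where
\[
\Xi_B=\pi_B\int_{\mathrm U(B)}\Big[(\cC^{VU})'\big(a(VU)\big)v(VU)-(\cC^{VU})'\big(a(U)\big)v(U)\Big]\dd V .
\]
We claim that
\begin{equation}\label{eq:claims}
\tn\Xi\le C_0(\tn{Yv}+\tn{Yv^a}),\qquad\tn{\phi'}\le C_0(1+R^2\tn{Yv}),\qquad\|\phi'\|_+\lessapprox|I|^{1/2},
\end{equation}
the first two at each time.

Fix a time, and let $x\in B$ and $V\in\mathrm U(B)$ be uniform. For $g\in\{a,v\}$ put
\[
g^\circ=(VUg(U))_x,\qquad y_g=\big(VU[g(VU)-g(U)]\big)_x,\qquad g_B=L^{-1/2}\|\pi_Bg\| .
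\]
Then $g^\circ+y_g$ is the value of $(Ug)_x$ at $VU$. Given $(U,B)$, the variable $g^\circ$ is a coordinate of a uniformly rotated vector. So it has $L^2$ norm $g_B$ and $L^p$ norm at most $C\sqrt p\,g_B$. Let $\bar y_g$ be the conditional $L^2$ norm of $y_g$. Then $\Av_B\E\bar y_g^2=2\tn{Yg}^2$.

By Hoeffding's inequality for the random sample $B$, we have $a_B\le C_0$ w.v.h.p. Write $V=\ee^X$ with $X\in\mathfrak u(B)$ and $\|X\|\le\pi$, and integrate Lemma~\ref{lem:deriv}(c) along the Haar distributed matrices $\ee^{sX}U$. This gives $|y_a|\lessapprox\psi$ w.v.h.p.

Now test $\Xi_B$ against a vector $w=\pi_Bw$ with $w_B=1$. The integrand is bounded by a constant times
\[
|w^\circ|\big[(1+|a^\circ|)^2|y_v|+(1+|a^\circ|)|v^\circ||y_a|\big].
\]
H\"older's inequality with exponents $6,6,6,2$ yields
\begin{equation}\label{eq:XiB}
L^{-1/2}\|\Xi_B\|\le C_0(\bar y_v+v_B\bar y_a).
\end{equation}

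It remains to control large values of $v_B$. Let $s_1(\lambda)$ and $s_2(\lambda)$ be the $L^2$ norms, in all the randomness, of $(v_B-\lambda)_+$ and $(|(Uv)_x|-\lambda)_+$. For $\lambda\ge C_0$, Hoeffding's inequality shows that w.v.h.p.\ the block average of $\min\{|(Uv)_x|,2R\lambda\}^2$ is at most $\lambda^2$. Hence $s_1(\lambda)\le s_2(2R\lambda)$.

On the other hand, $|v^\circ|=\zeta v_B$, where $\zeta$ has conditional $L^2$ norm one and $\zeta\le R$ w.v.h.p. Then $(|v^\circ|-2R\lambda)_+\le\zeta(v_B-2\lambda)_+$. Since $VU$ is Haar distributed,
\[
s_1(\lambda)\le s_2(2R\lambda)\le s_1(2\lambda)+\sqrt2\,\tn{Yv}.
\]
As $s_1$ vanishes beyond $C_0\sqrt N$, iteration gives $s_1(C_0)\lesssim\log N\,\tn{Yv}$. In \eqref{eq:XiB} we now use
\[
v_B\bar y_a\le C_0\bar y_a+L^C\psi\,(v_B-C_0)_+ .
\]
Since $\tn\Xi\le\tn{(\Xi_B)_B}$, this proves the first claim in \eqref{eq:claims}.

For the second claim, evaluate $(\cC'(u)Uv)_x$ at $VU$. It is bounded by $3(1+|a^\circ|)^2|v^\circ|+CR^2|y_v|$, and H\"older's inequality applies again.

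For the third claim, let $X$ be supported outside $B$. Then
\[
\|\partial_X\phi_B'\|^2\lesssim\sum_{x\in B}\big(R^4|(U\partial_Xv)_x|^2+R^2|(Uv)_x|^2|(U\partial_Xa)_x|^2\big).
\]
Lemma~\ref{lem:deriv}(b) gives $\sum_X|(U\partial_Xa)_x|^2\lessapprox N$. The claim follows from the Poincar\'e inequality on $\mathrm U(B')$ and admissibility.

\smallskip\noindent\underline{Step 3: Closing the estimate.}
Let $S=\|Yv\|_2$ and $S_a=\|Yv^a\|_2$. We test against $\phi=Y\ee^{-\psi\cN}v$. By \eqref{eq:S2} and the spectral theorem, $\|\phi-Yv\|_2\lessapprox\psi^{1/2}$. Next apply \eqref{eq:S2} to the family $(Q_{B'}\ee^{-\psi\cN}v)_{B'}$ and use \eqref{eq:poinc}. Together with the trivial bound on the first term of $\|\cdot\|_+$, this gives
\[
\|\phi\|_+\le\|\phi\|_2+L^C\|(1+\psi\cN)^{1/2}\ee^{-\psi\cN}\cN^{1/2}v\|_\cV\lessapprox S+1 .
\]
For a subinterval $I'$, \eqref{eq:S1} applied to $\mathbf 1_{I'}\phi$ now gives $\tn{\int_{I'}\ee^{\ii t\Lambda}Y^*\phi\dd t}\le C_0(S+1)$.

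By \eqref{eq:split}, $v$ is the sum of a free wave and $-\ii\eps c_L\cG(Y^*\phi'+\Xi)$. We pair this with $Y^*\phi$. The preceding bound handles the free wave and $\Xi$, and \eqref{eq:S1} handles $\phi'$. Using \eqref{eq:claims} and $\eps|I|^{1/2}\le1/K$, we get
\[
S^2\le C_0(S+1)\Big(1+\eps\|\phi'\|_2+\eps\int_I\tn\Xi\dd t\Big)\le C_0(S+1)\Big(1+\frac{S+S_a}K\Big).
\]
For large $K$, the choice $v=v^a$ gives $S_a\le C_0$. Then $S\le C_0$ for every admissible $v$. Applying \eqref{eq:S1} and \eqref{eq:claims} once more, we conclude for $I=[s,t]$ that
\begin{equation}\label{eq:incr}
\tn{\tilde v(t)-\tilde v(s)}\le C_0\eps\Big(\|\phi'\|_2+L^C\psi^{1/2}|I|^{1/2}+\int_I\tn\Xi\Big)\le C_0\eta,\qquad\eta:=\eps\sqrt{|I|+L}.
\end{equation}

\smallskip\noindent\underline{Step 4: The operator norm.}
We select the most expanded directions in a smooth way. Regard $\Delta=\tilde J(t,s)-1$ as a real $2N\times2N$ matrix, and let $A=\Delta^{\mathsf T}\Delta+\eta^2$ and $p=\lceil\log N\rceil$. Let $v$ be the family of solutions of \eqref{eq:lin} given by the columns of
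\[
\tilde v(s)=\chi\sqrt N\,A^p/\|A^p\|_\HS .
\]
We check admissibility. Where $\chi\ne0$ we have $\|J\|\le6$ on $I$, so $\|v\|^2\le36N$. In the eigenbasis of $A$, the mean value theorem gives
\[
\|\partial_XA^p\|_\HS^2\le2p^2\|(\partial_XA)A^{p-1}\|_\HS^2 .
\]
By \eqref{eq:sympl}, Lemma~\ref{lem:deriv}(d) also holds for $J^{\mathsf T}$. Since $\|\Delta\|\lesssim\eta$ and $A\ge\eta^2$, we obtain
\[
\sum_X\|\partial_XA^p\|_\HS^2\lessapprox N\eta^4\|A^{p-1}\|_\HS^2\le N\|A^p\|_\HS^2 .
\]
The derivatives of $\chi$ vanish w.v.h.p., so $\tn{\cN^{1/2}v(s)}\lessapprox1$. Differentiating $\tilde v(r)-\tilde v(r')=(\tilde J(r,r')-1)\tilde v(r')$ and using Lemma~\ref{lem:deriv}(d) gives $\|\cN^{1/2}v\|_\cV\lessapprox1$.

Thus \eqref{eq:incr} applies. By H\"older's inequality, $\tr A^{2p+1}/\tr A^{2p}\ge(2N)^{-1/(2p)}\|A\|$. Hence
\[
\E\chi^2\|\Delta\|^2\le C_0\big(\tn{\Delta\tilde v(s)}^2+\eta^2\big)\le C_0\eta^2,
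\]
which proves Lemma~\ref{lem:main}. \qed

\section{Kinetic limit: Proof of Theorem \ref{thm:kin}}\label{sec:kin}
We keep the setting of Section~\ref{sec:stab} with $t_*=T$, so that $\chi=1$ w.v.h.p. The real function $\hat\rho$ is the Bessel function of order one at $2\sigma$, divided by $\sigma$. It decays like $|\sigma|^{-3/2}$ and is thus integrable. With $\mu_\tau=n_\tau\rho$, Fourier inversion turns \eqref{eq:kwe} into
\begin{equation}\label{eq:kwe2}
\partial_\tau n=\Gamma[\mu]-2n\RE\Sigma[\mu],
\end{equation}
where
\[
\Gamma[\mu](\lambda)=4\RE\int_0^\infty\ee^{\ii\sigma\lambda}|\hat\mu|^2\hat\mu\dd\sigma,\qquad
\Sigma[\mu](\lambda)=\int_0^\infty\ee^{\ii\sigma\lambda}\hat\rho\,\big(4|\hat\mu|^2-2\hat\mu^2\big)\dd\sigma .
\]
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Regularity]\label{lem:reg}
Equation \eqref{eq:kwe} has a unique global Lipschitz solution. It conserves $\int\dd\mu_\tau$ and $\int\lambda\dd\mu_\tau$, and $n_\tau\ge\ee^{-C\tau}n_0$. Uniformly in $\tau\le\tau_0$, the functions $n_\tau$ and $\Sigma[\mu_\tau]$ are bounded and Lipschitz, and $|\hat\mu_\tau(\sigma)|\lesssim(1+|\sigma|)^{-1}$.
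\end{lemma}

Let $f$ be a deterministic diagonal matrix with $\|f\|\le1$. We use two kinds of test paths:
\begin{itemize}
\item[(I)] $w(t)=fa(t)$ on $I=[0,t_1]$, with $f$ real;
\item[(II)] $w(t)=f\ee^{-\ii(t-s)\Lambda}a(s)$ on $I=[s,t_1]$.
\end{itemize}
Let $J_+$ be the complex linear part of $J$. Define the correlation and response functions
\[
c(t,r)=\tfrac1N\langle a(r),a(t)\rangle,\qquad c_w(t,r)=\tfrac1N\langle a(r),w(t)\rangle,\qquad\fr(t,r)=\langle J_+(t,r)\rangle .
\]
Put $\fr_w=\langle fJ_+(t,r)\rangle$ in case (I), and $\fr_w=\mathbf 1_{r<s}\langle f\ee^{-\ii(t-s)\Lambda}J_+(s,r)\rangle$ in case (II).

\begin{lemma}[Memory formula]\label{lem:memory}
In both cases, up to an error $\lessapprox\psi$,
\begin{equation}\label{eq:memory}
-\frac{\ii\eps}N\int_I\E\langle Uw,F(u)\rangle\dd t=\eps^2\int_I\int_0^t\E\chi\Big[2\bar\fr_w|c|^2c-\bar c_w\big(4\fr|c|^2-2\bar\fr c^2\big)\Big]\dd r\dd t .
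\end{equation}
\end{lemma}

We prove this in Section~\ref{sec:memory}. Put
\[
m_k(t)=\E|a_k(t)|^2,\qquad C_k(t,s)=\E\,\tilde a_k(t)\overline{\tilde a_k(s)},\qquad\nu_t=\frac1N\sum_km_k(t)\delta_{\lambda_k}.
\]
In case (I), twice the real part of the left side of \eqref{eq:memory} is the increment of $N^{-1}\sum_kf_km_k$ over $I$. In case (II), the left side is the increment of $N^{-1}\sum_k\bar f_kC_k(\cdot,s)$. By \eqref{eq:conc} and Lemma~\ref{lem:deriv}(b), w.v.h.p.
\begin{equation}\label{eq:selfav}
|c-\E c|+|c_w-\E c_w|\lessapprox N^{-1/2}\le\psi .
\end{equation}

Let $\ell=\psi^{-1/3}$. Let $\vartheta$ be a smooth even cutoff that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. We split the $r$ integral in \eqref{eq:memory} using $\vartheta(\sigma/\ell)$, where $\sigma=t-r$.

\smallskip\noindent\underline{The distant past:}
Let
\[
\beta(t_1)=\sup\{|\E c(t,r)|:t\le t_1,\ t-r\ge\ell\},
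\]
and $\beta(t_1)=0$ for $t_1<\ell$. As functions of $r$, the four kernels $c,c_w,\fr,\fr_w$ have $L^2$ norm $\lessapprox1$ w.v.h.p. For $c$ and $c_w$ this is Lemma~\ref{lem:deriv}(a). For $\fr$ and $\fr_w$, take the trace in the basis $(\xi_x)$ and apply Lemma~\ref{lem:linear}(b) to adjoint solutions. In each term of \eqref{eq:memory}, we bound two factors $c$ by their supremum and the other two factors in $L^2$. The distant past therefore contributes $\lessapprox\beta(t_1)^2+\psi$.

\smallskip\noindent\underline{The recent past:}
For $\sigma\le2\ell$, the interaction picture quantities $\tilde J$ and $N^{-1/2}\tilde a$ change by $\lessapprox\eps\ell$. Together with \eqref{eq:rigid} and \eqref{eq:selfav}, this allows the following replacements, with errors $\lessapprox\ell\psi$:
\[
c\to\hat\nu_t(\sigma),\qquad\fr\to\hat\rho(\sigma),\qquad
\bar c_w\to\frac1N\sum_k\bar f_k\ee^{\ii\sigma\lambda_k}\times\begin{cases}m_k(t)&\text{in (I)},\\ C_k(t,s)&\text{in (II)}.\end{cases}
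\]
In case (I) we also replace $\bar\fr_w$ by $N^{-1}\sum_kf_k\ee^{\ii\sigma\lambda_k}$. In case (II), $\fr_w$ vanishes here unless $t\le s+2\ell$. These times, and the times $t\le2\ell$, contribute $O(\eps^2\ell^2)$.

Let $\Gamma^\ell$ and $\Sigma^\ell$ be $\Gamma$ and $\Sigma$ with $\vartheta(\sigma/\ell)$ inserted. Since $f$ is arbitrary, we have shown that
\begin{align}
m_k(t)&=m_k(0)+\eps^2\int_0^t\big(\Gamma^\ell[\nu_r]-2m_k(r)\RE\Sigma^\ell[\nu_r]\big)(\lambda_k)\dd r+\mathcal E_k(t),\label{eq:m}\\
C_k(t,s)&=m_k(s)-\eps^2\int_s^t\Sigma^\ell[\nu_r](\lambda_k)\,C_k(r,s)\dd r+\mathcal E_k(t,s).\label{eq:C}
\end{align}
Both errors are $\lessapprox\psi^{1/3}+\beta(t)^2$ in the norm $\|m\|_1=N^{-1}\sum_k|m_k|$.

\smallskip\noindent\underline{Comparison with the kinetic solution:}
The integrands in \eqref{eq:m} and \eqref{eq:C} are Lipschitz on $\|\cdot\|_1$-bounded sets, uniformly in $N$. For $\Sigma^\ell$ this follows from $\hat\rho\in L^1$. The function $\Gamma^\ell[\nu]$ is $4\pi\,\nu*\check\nu*\nu$, where $\check\nu$ is the reflection of $\nu$, convolved with a Schwartz mollifier of width $1/\ell$. By \eqref{eq:rigid}, each translate of this mollifier, evaluated at the $\lambda_k$, has bounded $\|\cdot\|_1$ norm.

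By Lemma~\ref{lem:reg} and \eqref{eq:rigid}, the functions $n_{\eps^2t}(\gamma_k)$ and $h_{t,s}(\gamma_k)$, where
\[
h_{t,s}:=n_{\eps^2s}\exp\Big(-\int_{\eps^2s}^{\eps^2t}\Sigma[\mu_\tau]\dd\tau\Big),
\]
solve \eqref{eq:m} and \eqref{eq:C} with errors $O(\ell^{-2}+\ell^2N^{-1/2})$. Gronwall's lemma gives
\begin{equation}\label{eq:gron}
\big\|m(t)-n_{\eps^2t}(\gamma_\cdot)\big\|_1+\sup_{s\le t}\big\|C(t,s)-h_{t,s}(\gamma_\cdot)\big\|_1\lessapprox\psi^{1/3}+\beta(t)^2 .
\end{equation}
Now $\E c(t,s)=N^{-1}\sum_k\ee^{-\ii(t-s)\lambda_k}C_k(t,s)$. Since $h_{t,s}$ is Lipschitz, \eqref{eq:rigid} and integration by parts give, for $\ell\le\sigma\le T$,
\[
\Big|\frac1N\sum_k\ee^{-\ii\sigma\lambda_k}h_{t,s}(\gamma_k)\Big|\lesssim\frac1\sigma+\frac1{\sqrt N}+\frac{RT}N\lesssim\psi^{1/3}.
\]
Hence $\beta\lessapprox\psi^{1/3}+\beta^2$. At $t=\ell$ there is no distant past, so $\beta(\ell)\lessapprox\psi^{1/3}$. As $\beta$ is continuous on $[\ell,T]$, it follows that $\beta(T)\lessapprox\psi^{1/3}$.

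For small $\kappa$, \eqref{eq:gron} and \eqref{eq:selfav} now give both claims of Theorem~\ref{thm:kin}, conditionally on $\Lambda$. By mass conservation, the complement of \eqref{eq:rigid} contributes a negligible amount. \qed

\subsection{Proof of Lemma \ref{lem:memory}}\label{sec:memory}
We first show that an almost invariant tensor is close to its Gaussian average. For a real $8$-linear map $\mathbf t$ from $(\C^N)^8$ to $\C$, let $\|\mathbf t\|_\infty$ be its largest modulus on arguments from $\{e_x,\ii e_x\}$. Let $\cL_X\mathbf t$ be the derivative of $\mathbf t(\ee^{sX}\cdot,\dots,\ee^{sX}\cdot)$ at $s=0$. If $G$ has independent complex Gaussian entries of variance $1/N$, then
\begin{equation}\label{eq:gauss}
\|\mathbf t-\E\,\mathbf t(G\cdot,\dots,G\cdot)\|_\infty\lesssim\max_X\|\cL_X\mathbf t\|_\infty+N^{-1}\|\mathbf t\|_\infty,
\end{equation}
with the maximum over elementary $X$.

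Indeed, let $\mathcal A=-N^{-1}\sum_X\cL_X^2$. Only $O(N)$ generators touch the sites of a given entry. So $\mathcal A$ is bounded for $\|\cdot\|_\infty$, and $\|\mathcal A\mathbf t\|_\infty\lesssim\max_X\|\cL_X\mathbf t\|_\infty$. The space of these tensors contains boundedly many types of irreducible representations. On each nontrivial one, the Casimir operator $N\mathcal A$ is at least $N$. Hence the projection onto invariant tensors is a product $\Pi=\prod_j(1-\mathcal A/\alpha_j)$ of bounded length, with all $\alpha_j\ge1$. It follows that $\|\mathbf t-\Pi\mathbf t\|_\infty\lesssim\|\mathcal A\mathbf t\|_\infty$. Finally, $\Pi$ is the Haar average. The Weingarten function of order four is $N^{-4}(\delta_{\mathrm{id}}+O(1/N))$ \cite{Collins}, and its leading term gives the Gaussian average. This proves \eqref{eq:gauss}.

\smallskip\noindent\underline{Integration by parts:}
Apply the operation $\cC\mapsto\cC_X$ of \eqref{eq:CX} twice. Using $\sum_XX_{xy}X_{x'y'}=-\delta_{xy'}\delta_{yx'}$, one finds
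\begin{equation}\label{eq:casimir}
-\sum_X(\cC_X)_X(u)=4(N+1)\cC(u)-8\|u\|^2u=4(N+1)F(u).
\end{equation}
Haar invariance gives $\E\,\partial_X[\chi\langle Uw,\cC_X(u)\rangle]=0$. Summing over $X$, we obtain
\begin{equation}\label{eq:ibp}
\frac1N\E\langle Uw,F(u)\rangle=\frac1{4N(N+1)}\sum_X\E\chi\Big[\langle U\partial_Xw,\cC_X(u)\rangle+\langle Uw,\cC_X'(u)U\partial_Xa\rangle\Big]
\end{equation}
up to a negligible error. Diagonal $X$ do not contribute. We insert
\[
\partial_Xa(t)=-\eps\int_0^tJ(t,r)\,\ii\,U^*\cC_X(u(r))\dd r,
\]
multiply by $\eps$ and integrate over $I$.

\smallskip\noindent\underline{Replacing two rows by Gaussian vectors:}
If $X$ is supported on $\{x,y\}$, its summand is now a bounded linear combination of terms $\E\chi\,\mathcal T(\xi^1,\dots,\xi^8;U)$, with all $\xi^j\in\{\xi_x,\xi_y\}$. Up to complex conjugation,
\[
\mathcal T=\eps\int_Ip(t)\langle\xi^4,g(t)\rangle\dd t .
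\]
Here $p$ is a product of three factors $\langle\xi^j,a\rangle$, $\langle\xi^j,w\rangle$ or their conjugates, with $j\le3$. Let $z$ solve \eqref{eq:lin} with zero initial value and source $\eps p'(t)\xi^5$, where $p'$ is a similar product for $j=6,7,8$, times a constant. Then $g$ is either $z$ or the path obtained from $z$ as $w$ is obtained from $a$.

We apply \eqref{eq:gauss} to $\mathbf t=\E\chi\,\mathcal T(U^*\cdot,\dots,U^*\cdot\,;U)$. Let the $\xi^j$ be arbitrary vectors from $\{\xi_{x'},\ii\xi_{x'}\}$. Then $|p|+|p'|\lessapprox1$ by Lemma~\ref{lem:deriv}(a), and $\|z\|_\cV\lessapprox1$ by \eqref{eq:local}. So $|\mathcal T|\lessapprox\eps\sqrt T\lesssim1$ by Lemma~\ref{lem:linear}(b). By duality, the real and imaginary parts of $\mathcal T$ also have the form $\eps\RE\int p'\langle z^*,\xi^5\rangle$. Here $z^*$ solves the adjoint equation with a source or final value built from $p\,\xi^4$, and $\|z^*\|_\cV\lessapprox1$ for the same reason.

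By Haar invariance, $\cL_{X'}\mathbf t$ is the expectation of $\partial_{X'}(\chi\mathcal T)$ with the $\xi^j$ held fixed. Let $X'$ be elementary. Lemmas~\ref{lem:deriv}(c) and~\ref{lem:linear}(b) give $\|\partial_{X'}p\|_{L^2}+\|\partial_{X'}p'\|_{L^2}\lessapprox1$. So the derivatives of $p$ and $p'$ contribute $\lessapprox\eps$. The derivative of the propagator contributes at most $\eps\int|\langle z^*,Z_{X'}z\rangle|\lessapprox\psi$. Thus $\|\cL_{X'}\mathbf t\|_\infty\lessapprox\psi$.

By \eqref{eq:gauss}, with an error $\lessapprox\psi$, we may replace the explicit vectors $\xi_x,\xi_y$ by Gaussian vectors of covariance $1/N$. These are independent of each other and of $(a,J,\chi)$.

\smallskip\noindent\underline{Wick's theorem:}
Consider first the pairings in which $\xi^4$ and $\xi^5$ are not paired with each other. They contain a factor $N^{-2}$ times a matrix element of a bounded operator between two vectors of norm $O(\sqrt N)$. Their total contribution is $O(\eps^2T^2/N)=O(\psi^2)$.

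Pairing $\xi^4$ with $\xi^5$ replaces $U\partial_Xa(t)$, on the two sites, by $-\ii\eps\int\fr\,\cC_X(u(r))\dd r$. The same holds for $U\partial_Xw$ with $\fr_w$. The remaining Gaussian vectors in $\C^2$ have a $\mathrm U(2)$-invariant law. So we may move the operation $\cC\mapsto\cC_X$ from the factor at time $t$ to the factor at time $r$, with a change of sign.

By \eqref{eq:casimir} in dimension two, the sum over $X\in\mathfrak u(2)$ turns the factor at time $r$, at the site $x$, into $4(|u_x|^2-2|u_y|^2)u_x$. Averaging over the second Gaussian vector gives $4\mathcal W$, where $\mathcal W=(|u_x(r)|^2-2c(r,r))u_x(r)$ is the Wick cube. There are $N(N-1)/2$ pairs with two sites each, so the total prefactor in \eqref{eq:ibp} is $1+O(1/N)$. Write $w_x$ for the Gaussian variable replacing $(Uw)_x$. For $\varrho\in\C$, the remaining Gaussian expectations are
\[
\E\,\overline{\mathcal W}\,\cC(u_x(t))=2|c|^2c,\qquad
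\E\,\bar w_x\,\cC'(u_x(t))[\varrho\mathcal W]=\bar c_w\big(4\varrho|c|^2+2\bar\varrho c^2\big).
\]
The first is multiplied by $\ii\eps\bar\fr_w$, and in the second $\varrho=-\ii\eps\fr$. Multiplying by $-\ii$ gives \eqref{eq:memory}. \qed

\section{Thermalization: Proof of Theorem \ref{thm:therm}}\label{sec:therm}
By Theorem~\ref{thm:kin} and \eqref{eq:rigid}, the inner limit is $\int\varphi\dd\mu_\tau$. We must show that $\mu_\tau\to\mu_\infty$ weakly.

Let $h=1/n$, and let $P_\lambda$ be the measure $\delta(\lambda-\omega_1+\omega_2-\omega_3)\prod_j\rho(\omega_j)\dd\omega_j$. Its mass $(\rho*\rho*\rho)(\lambda)$ is bounded below on $[-2,2]$, and its marginals are $\lesssim\rho$. Symmetrizing \eqref{eq:kwe} gives the $H$-theorem \cite[Section~1.6]{DGH},
\[
\frac{\mathrm d}{\mathrm d\tau}\int\rho\log n=\mathcal D:=\pi\iint n\,n_1n_2n_3\,(h-h_1+h_2-h_3)^2\dd P_\lambda\,\rho(\lambda)\dd\lambda .
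\]
Since $\int\rho(\log n)_+\le\mathfrak m$, we get $\int_0^\infty\mathcal D\dd\tau<\infty$ and $\sup_\tau\int\rho(\log h)_+<\infty$. Also $\mu_\tau$ is uniformly Lipschitz in total variation. So every limit point $\mu$ is attained along a sequence of times with $\mathcal D\to0$. We fix such a sequence.

For $A$ large, the set $\{\max_jh_j\le A\}$ carries at least half the mass of $P_\lambda$, for all $\lambda$ and $\tau$. Let $h^A(\lambda)$ be the $P_\lambda$-average of $h_1-h_2+h_3$ over this set. Then $|h^A|\le2A$, and Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int\rho\,n\,(h-h^A)^2\le C_A\mathcal D\to0 .
\end{equation}
On $\{h>4A\}$ we have $n(h-h^A)^2\ge A$, so the $\rho$-measure of this set tends to zero.

Consequently $h^{4A}$ differs by $o(1)$, uniformly, from the unrestricted average formed with $\min\{h,4A\}$ in place of $h$. These averages are equicontinuous: they are convolutions of uniformly bounded functions with $\rho*\rho$, divided by $\rho*\rho*\rho$. Along a subsequence, $h^{4A}$ thus converges uniformly to a continuous function $h_\infty$. By \eqref{eq:jensen} with $4A$ in place of $A$,
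\begin{equation}\label{eq:hinf}
\int\rho\,n\,(h-h_\infty)^2\to0 .
\end{equation}

In particular $h\to h_\infty\ge0$ in $\rho$-measure. Since $\mathcal D\to0$, we get
\[
h_\infty(\lambda)+h_\infty(\omega_2)=h_\infty(\omega_1)+h_\infty(\omega_3)\qquad\text{whenever }\lambda+\omega_2=\omega_1+\omega_3 .
\]
Hence $h_\infty$ is affine. By Cauchy--Schwarz and \eqref{eq:hinf}, $\int\rho\,|1-nh_\infty|\to0$. Therefore $h_\infty\mu=\rho$.

It follows that $h_\infty$ is a positive multiple of $1+p^2-p\lambda$ for some $|p|\le1$. Moreover $\mu=\rho/h_\infty$, plus possibly an atom at $\pm2$ if $p=\pm1$. By the generating function of the Chebyshev polynomials, $\rho/(1+p^2-p\lambda)$ has mass $1$ and first moment $p$. The two conservation laws now force $\mu=\mu_\infty$. \qed

\appendix
\section{Additional proofs}\label{app}
\subsection{Proof of Lemma \ref{lem:linear}}
By \eqref{eq:rigid}, every interval of length $1/T$ contains $O(N/T)$ eigenvalues.

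\smallskip\noindent\underline{Proof of (a):}
Let $G_E=(\Lambda-E-\ii/T)^{-1}$. Then \eqref{eq:rigid} gives $|\langle G_E\rangle|\le2$ and $\|G_E\|_\HS^2\lesssim NT$. Conjugate by $\ee^{t/T}$ and use Plancherel's theorem. This bounds $\|\cG_0\|$ by $\ee\sup_E|\langle G_E\rangle|$, and the norm in (a) by
\[
\ee\sup_E|\langle\xi_x,(G_E-\langle G_E\rangle)\xi_y\rangle| .
\]
For any unit vector $e$, the vector $U^*e$ is a normalized Gaussian vector. By polarization and the Hanson--Wright inequality, the matrix element is $\prec\|G_E\|_\HS/N\lesssim\psi$. A grid in $E$ finishes the proof.

\smallskip\noindent\underline{Proof of (b):}
The first bound follows from (a), a $TT^*$ argument and the dyadic decomposition.

For the second, let $e,e'$ be unit vectors with at most $s$ nonzero entries. The function $\langle e,U(\ee^{-\ii\sigma\Lambda}-\langle\ee^{-\ii\sigma\Lambda}\rangle)U^*e'\rangle$ of $U$ is centered and $4$-Lipschitz. Use concentration and a net of size $N^{O(s)}$. This shows that w.v.h.p.\ it is $\lesssim\log N\sqrt{s/N}$, for all $s,e,e'$ and all $|\sigma|\le T$.

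Let $g$ be a free wave of norm one. The set $S_\lambda(t)=\{x:|(Ug(t))_x|>\lambda\}$ has at most $\lambda^{-2}$ elements. We apply $TT^*$ to the restriction of free waves to these sets, and treat the scalar part of the kernel by $\|\cG_0\|\le2\ee$. This gives
\[
\int_I\|\mathbf 1_{S_\lambda(t)}Ug(t)\|^2\dd t\lesssim1+\frac{|I|\log N}{\lambda\sqrt N}.
\]
Integrate over $\lambda\in[N^{-1/2},1]$, and use the trivial bound $|I|$ for smaller $\lambda$. We get $\int_I\|Ug\|_{\ell^3}^3\lesssim(\log N)^2(1+|I|/\sqrt N)$.

For a path with $\|g\|_*\le1$, stop the dyadic decomposition at intervals of length about $L$. In $L^3$, level $j$ contributes $\lesssim2^{j/3}2^{-j/2}$ times the bound for a free wave. The remainder has size $O(\eps\sqrt L)$, and $T(\eps\sqrt L)^3=o(1)$.

\smallskip\noindent\underline{Proof of (c):}
Partition $\R$ into intervals $\Omega$ of length $1/T$, and define seminorms by
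\[
q_\Omega(W)^2=\sum_{\lambda_k-\lambda_l\in\Omega}\big|(U^*(W-\langle W\rangle)U)_{kl}\big|^2 .
\]
There are $O(N^2/T)$ terms, each with expectation $O(\|W\|_\HS^2/N^2)$. For a set $S$ of sites, $q_\Omega(\mathbf 1_S)$ is $2$-Lipschitz in $U$. By concentration and a union bound, w.v.h.p.
\[
q_\Omega(\mathbf 1_S)\lesssim\sqrt{|S|/T}+\log N\sqrt{|S|/N}\lesssim\sqrt{|S|/T}
\]
for all $S$ and $\Omega$. Decomposing a diagonal $W$ into level sets gives $q_\Omega(W)^2\lesssim T^{-1}\log N\,\|W\|_\HS^2$, simultaneously for all $W$.

Let $\widehat W(\omega)=\int_I\ee^{\ii\omega t}W(t)\dd t$. The $(k,l)$ entry of the first matrix in (c) is that of $U^*(\widehat W-\langle\widehat W\rangle)U$ at $\omega=\lambda_k-\lambda_l$. We apply $\sup_\Omega|h|^2\lesssim\int_\Omega(T|h|^2+T^{-1}|h'|^2)$ to each entry. The squared norm is then at most a constant times
\[
\log N\int_\R\big(\|\widehat W\|_\HS^2+T^{-2}\|\widehat W'\|_\HS^2\big)\dd\omega\lesssim\log N\int_I\|W\|_\HS^2\dd t .
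\]
For the second matrix, use $\lambda_k+\lambda_l$ and $\E|(U^*W\bar U)_{kl}|^2\le2\|W\|_\HS^2/N^2$ in the same argument. \qed

\subsection{Proof of Lemma \ref{lem:reg}}
We have
\[
\Gamma=4\pi\,\mu*\check\mu*\mu,\qquad2\RE\Sigma=4\pi(2\rho*\check\mu*\mu-\mu*\rho*\mu).
\]
Since $\rho'\in L^1$, also $\|\mu'\|_{L^1}\lesssim\|n\|_{\mathrm{Lip}}$. So the right side of \eqref{eq:kwe2} is a bounded cubic map on Lipschitz functions, and a unique local solution exists. Positivity and the two conservation laws are shown in \cite[Section~1.6]{DGH}.

Conservation of mass gives $|\Sigma|\lesssim1$ and $0\le\Gamma\lesssim\|n\|_\infty$. Hence $n_\tau\ge\ee^{-C\tau}n_0$, and $\|n\|_\infty$ grows at most exponentially. Next, $\|\Gamma'\|_\infty\lesssim\|n\|_\infty\|n\|_{\mathrm{Lip}}$ and $\|\RE\Sigma'\|_\infty\lesssim\|n\|_\infty$. Gronwall's lemma therefore bounds $\|n\|_{\mathrm{Lip}}$ on bounded time intervals. Finally, $\mu'\in L^1$ gives $|\hat\mu(\sigma)|\lesssim(1+|\sigma|)^{-1}$, so $\Sigma$ can be differentiated under the integral. \qed

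\end{document}
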